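# Braid stability and topological entropy for the spectral norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that braids of nondegenerate periodic orbits of an area-preserving diffeomorphism of a closed surface persist under perturbations that are small in the Oh–Schwarz spectral norm $\gamma$. Consequently, topological entropy is lower semicontinuous for $\gamma$. The main step is to show that $\gamma$ and Connery-Grigg's PSS-image norm define the same topology. For this we straighten a $\gamma$-small map by an anisotropic curve shortening flow.

## 1. Introduction

Let $(\Sigma,\omega)$ be a closed connected symplectic surface. All maps are smooth, and Floer homology is taken over $\mathbb F_2$. A finite set of simple periodic orbits of $\varphi\in\mathrm{Symp}(\Sigma,\omega)$ is a *braid* in the mapping torus $Y_\varphi$, that is, a link transverse to the fibres. A map is *nondegenerate* if all fixed points of all its iterates are nondegenerate.

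The group $\mathrm{Ham}(\Sigma,\omega)$ carries three conjugation-invariant norms
$$\gamma\le\gamma_{\rm im}\le\|\cdot\|_{\rm Hofer}.$$
Here $\gamma$ is the usual spectral norm, and $\gamma_{\rm im}$ is the PSS-image norm of Connery-Grigg [CG].

### Previous results

- Alves and Meiwes [AM] proved that a braid of freely homotopic nondegenerate fixed points of a Hamiltonian diffeomorphism persists under Hofer-small perturbations. They deduced that $h_{\rm top}$ is Hofer lower semicontinuous.
- Hutchings [H] extended this to all area-preserving maps and to orbits of arbitrary periods. Morabito [M] gave an approach by generating functions, and Grunder [G] gave a quantitative version. These results also concern the Hofer norm.
- Alves, Meiwes and Sohn [AMS] replaced the Hofer norm by $\gamma_{\rm im}$, for Hamiltonian diffeomorphisms and freely homotopic fixed points.

To my knowledge the case of $\gamma$ was open, and no upper bound for $\gamma_{\rm im}$ in terms of $\gamma$ was known. The two underlying spectral invariants are known to agree for autonomous Hamiltonians on aspherical surfaces [HLS, CG].

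### New results

**Theorem 1 (braid stability).** *Let $\varphi\in\mathrm{Symp}(\Sigma,\omega)$, and let $P$ be a finite set of nondegenerate simple periodic orbits of $\varphi$. There are $\delta>0$ and a $C^\infty$-neighbourhood $\mathcal U$ of $\varphi$ in $\mathrm{Symp}(\Sigma,\omega)$ with the following property. If $\varphi'\in\mathcal U$, $g\in\mathrm{Ham}(\Sigma,\omega)$, $\gamma(g)<\delta$, and $\psi=\varphi'g$ is nondegenerate, then $\psi$ has a set of simple periodic orbits whose braid is isotopic to that of $P$.*

The mapping tori are identified by a short isotopy from $\varphi$ to $\varphi'$ and a suitable Hamiltonian isotopy from the identity to $g$. The latter is unique up to homotopy unless $\Sigma=S^2$.

**Theorem 2 (entropy).** *For every $\varphi\in\mathrm{Symp}(\Sigma,\omega)$ and $\varepsilon>0$ there are $\delta>0$ and a $C^\infty$-neighbourhood $\mathcal U$ of $\varphi$ such that*
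$$h_{\rm top}(\varphi'g)\ge h_{\rm top}(\varphi)-\varepsilon\qquad\text{whenever }\varphi'\in\mathcal U\text{ and }\gamma(g)<\delta .$$
*In particular, $h_{\rm top}$ is $\gamma$-lower semicontinuous on every Hamiltonian isotopy class.*

On closed surfaces, Theorem 2 contains the semicontinuity theorems of [AM], [H] and [AMS]. Barcode entropy equals $h_{\rm top}$ for Hamiltonian diffeomorphisms of surfaces [CGG], so it too is $\gamma$-lower semicontinuous. This confirms, in dimension two, the conjecture suggested in the discussion of [CGGM, Problem 7.5].

Both theorems rest on the following one.

**Theorem 3.** *For every $\varepsilon>0$ there is $\delta>0$ such that $\gamma(g)<\delta$ implies $\gamma_{\rm im}(g)<\varepsilon$. Thus $\gamma$ and $\gamma_{\rm im}$ define the same topology on $\mathrm{Ham}(\Sigma,\omega)$.*

We do not obtain explicit values of $\delta$, and we do not prove that $\gamma=\gamma_{\rm im}$.

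### Method

Take a fine network $\Gamma$ of round circles and evolve $g(\Gamma)$ by a curve shortening flow. This gives a Hamiltonian path $g_s$ starting at $g$, with two properties.

First, along the network the generating Hamiltonian equals the rotation angle of $dg_s$, up to a constant and a bounded error. It may be huge, but it is controlled at fixed points of bounded index. Hence $\gamma_{\rm im}(g_s)$ cannot decrease quickly (§4).

Second, for a suitable anisotropy, the Floer bars between the evolving curves and certain test circles shrink at a definite rate. If $\gamma(g)$ is small, these bars soon disappear, and $g_s$ becomes $C^0$-small (§5).

Theorems 1 and 2 are deduced in §6.

## 2. Spectral invariants and rotation

Fix a metric of constant curvature $K$ with area form $\omega$. We use $\iota_{X_H}\omega=-dH$ and the action $\mathcal A=\int H\,dt-\int_{\rm capping}\omega$.

Let $\mathcal G=\widetilde{\mathrm{Ham}}\times\mathbb R$ be the group of Hamiltonians, where two are identified if they have the same mean and generate homotopic paths. We denote an element of $\mathcal G$ and its time-one map by the same letter. A smooth path $g_s$ in $\mathcal G$ has a generator $H_s$. The action of a smoothly varying capped fixed point $z_s$ of $g_s$ has derivative $H_s(z_s)$.

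### 2.1. The PSS-image invariant

For nondegenerate $H$, let $c(H)$ be the infimal action of a Floer cycle that represents the fundamental class and lies in the image of a chain-level PSS map. Then $\gamma_{\rm im}(g)$ is the infimum of $c(g)+c(g^{-1})$ over the lifts of $g$ to $\mathcal G$. Allowing all cycles that represent the fundamental class gives $\gamma$. We use these results of [CG].

- **(C1)** $|c(H)-c(H')|\le\int\max|H_t-H'_t|\,dt$, and $c$ extends to a function on $\mathcal G$ with $c(0)=0$.
- **(C2)** $c(gh)\le c(g)+c(h)$.
- **(C3)** For nondegenerate $H$, $c(H)$ is the action of a capped orbit of Conley–Zehnder index $1$.
- **(C4)** $\gamma_{\rm im}$ is $C^0$-continuous.

Let $z$ be a capped fixed point of an isotopy $g^t$, and let $0\ne v\in T_z\Sigma$. Write $\theta(v)$ for the angle turned by $dg^t v$ in an orthonormal frame that extends over the capping. Index $1$ implies $|\theta(v)|\le3\pi$ for all $v$.

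Call a capped fixed point of $g\in\mathcal G$ a *carrier* if its action is $c(g)$ and $|\theta(v)|\le3\pi$ for all $v$. Limits of carriers are carriers. By (C1), (C3) and approximation, every $g$ has a carrier.

**Lemma 2.1.** *Let $g_s$ be a smooth path in $\mathcal G$ with generator $H_s$, and let $\mu$ be a continuous function. If $H_s(z)\ge\mu(s)$ at every carrier $z$ of $g_s$, then $\frac{d}{ds}c(g_s)\ge\mu(s)$ almost everywhere.*

*Proof.* The function $c(g_s)$ is Lipschitz, so it suffices to prove the integrated inequality on each compact interval. By compactness, the hypothesis holds up to an arbitrarily small error for $C^\infty$-close paths. By transversality and Sard's theorem, we may therefore assume that $g_s$ has only nondegenerate fixed points for almost every $s$.

Take such an $s$ at which $c(g_s)$ is differentiable. Carriers at times $s_n\to s$ subconverge to a carrier $z$ of $g_s$, and eventually lie on the smooth branch of capped fixed points through $z$. Hence the derivative is $H_s(z)$. ∎

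### 2.2. The angle function

We use a version of Py's angle function [Py]. Let $G$ generate $g^t$, and let $0\neq v\in T_z\Sigma$. Put
$$\Theta_g(v)=\big(\text{angle turned by }dg^tv\text{ relative to parallel transport}\big)+K\int_0^1G_t(g^tz)\,dt .$$
This is a cocycle: $\Theta_{gh}(v)=\Theta_g(dh\,v)+\Theta_h(v)$. Its values at two vectors based at the same point differ by less than $\pi$. We write $\Theta_g(z)$ when this ambiguity does not matter.

The connection form on the unit tangent bundle has differential $-K\omega$. Stokes' theorem on a capping gives, at a capped fixed point,
$$\Theta_g(v)=\theta(v)+K\mathcal A. \tag{2.1}$$
In particular $\Theta$ vanishes for normalized contractible loops, so $\Theta_g$ depends only on $g\in\mathcal G$.

Let $e:[0,1]\to\Sigma$ be an immersed arc. Write $\kappa$ for geodesic curvature and $\ell$ for arclength. Stokes' theorem on the square $(t,p)\mapsto dg^t(e'(p))$ gives
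$$\int_{g(e)}\kappa\,d\ell-\int_e\kappa\,d\ell=\Theta_g(e'(1))-\Theta_g(e'(0)). \tag{2.2}$$

## 3. An anisotropic curve shortening flow

### 3.1. The flow

Let $W$ be a smooth function on the bundle of tangent lines of $\Sigma$. Assume that $|W|\le1$ and that its angular derivative along the fibres is at least $-1/2$. Move a curve with unit tangent $\mathbf t$ in the direction of its left normal, with speed
$$V=\kappa+\frac{d}{d\ell}W(\mathbf t). \tag{3.1}$$
This has the form $V=a(\mathbf t)\kappa+b(\mathbf t)$, with $a>0$ even and $b$ odd. For such equations the following is known.

- A smooth embedded closed curve evolves smoothly through embedded curves. It either exists for all time or shrinks to a point in finite time (Angenent [A2], Oaks [O]).
- Two distinct solutions meet in finitely many points at positive times. This number is nonincreasing and drops at each tangency. Each tangency is a limit of at least two intersection points at earlier times (Angenent [A1, A2]).

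Consider an immersed disc with convex corners whose sides move by (3.1). For a corner with exterior angle $e\in(0,\pi)$, put
$$\hat e=e+W(\mathbf t_{\rm out})-W(\mathbf t_{\rm in}).$$
The angle plus $W$ is increasing along each fibre, so $\hat e\in(0,\pi)$. By Gauss–Bonnet, the area $A$ of the disc satisfies
$$A'=-\oint V\,d\ell=KA-2\pi+\sum_{\rm corners}\hat e. \tag{3.2}$$

### 3.2. Choices

Fix a small $r>0$, and let $\alpha$ be the area of a ball of radius $r$. We require that balls of radius $10r$ are embedded and have less than half the total area, that $|K|\alpha\le\pi$, and that $6\alpha<\mathrm{Area}(\Sigma)$.

Choose finitely many points $o_i$ such that the open balls $B(o_i,r)$ cover $\Sigma$. Choose them generically, so that the circles $L_i=\partial B(o_i,r)$ and $\partial B(o_i,4r)$ are pairwise transverse and have no triple points. The graph $\Gamma=\bigcup L_i$ is connected. Its complementary components, called *faces*, are open discs. Each face lies in some $B(o_i,r)$ and has area less than $\alpha$.

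Let $\theta_i\in\mathbb R/\pi\mathbb Z$ be the angle from the circles centred at $o_i$ to a given tangent line. Choose $j\in(0,1/10)$ and $w\in(0,r/2)$ so small that the sets of tangent lines
$$N_i=\{\,|d(\cdot,o_i)-4r|\le2w,\ \ |\theta_i|\le4j\,\}$$
are pairwise disjoint and contain no tangent line of any $L_k$. Choose cutoffs $\chi_i:\Sigma\to[0,1]$ supported in $|d(\cdot,o_i)-4r|<2w$ and equal to $1$ where $|d(\cdot,o_i)-4r|\le w$.

For $\eta\in(0,j)$, choose a smooth odd function $p$ on $\mathbb R/\pi\mathbb Z$, supported in $[-4j,4j]$, with
$$|p|\le1,\qquad p'\ge-\tfrac12,\qquad p(\eta)=j.$$
Set $W=\sum_i\chi_i\,p(\theta_i)$.

The function $W$ vanishes on the tangent lines of the circles about $o_i$ whose radius is within $w$ of $4r$. It also vanishes for those whose radius is close to $r$. These circles evolve as concentric round circles.

**Convention.** The constants $C$ and $S_0>0$, and all $O(1)$ terms, depend only on $\Sigma$, $r$, the $o_i$, $j$, $w$ and the $\chi_i$. They depend neither on $\eta$ nor on the map $g$ below. We increase $C$ and decrease $S_0$ finitely many times, and assume $e^{|K|S_0}\le2$.

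Let $g\in\mathrm{Ham}(\Sigma,\omega)$ be arbitrary, and let $L_{i,s}$ be the solution of (3.1) with $L_{i,0}=g(L_i)$.

**Lemma 3.1.** *For $0\le s\le S_0$ the curves $L_{i,s}$ exist, are pairwise transverse, and have no triple points. They bound discs of area in $(\alpha/2,2\alpha)$, and the faces of their union have area at most $\alpha$. Moreover,*
$$\mathrm{Length}(L_{i,s})\le e^{Cs}\,\mathrm{Length}(gL_i).$$

*Proof.* The areas at time $0$ do not depend on $g$, and by (3.2) they change at a rate bounded by $C$. So for small $S_0$ the discs have the stated areas, and no curve shrinks to a point.

Up to the first tangency or triple point, the face areas likewise stay between a positive constant and $\alpha$. Just before such an event there would be a bigon or a triangle of arbitrarily small area. It would be a union of faces, which is impossible.

On the support of $\chi_i$ we have $\kappa=\partial_\ell\theta_i+\beta_i(\mathbf t)$ for a fixed smooth $1$-form $\beta_i$. Put $W_i=\chi_ip(\theta_i)$. Integrating by parts,
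$$\int\kappa\,\partial_\ell W_i=\int\chi_i\,p'\,(\partial_\ell\theta_i)^2+\int p\,d\chi_i(\mathbf t)\,\partial_\ell\theta_i-\int W_i\,\partial_\ell\big(\beta_i(\mathbf t)\big).$$
The right side is at least $-\frac12\int_{\mathbf t\in N_i}\kappa^2-C\int(1+|\kappa|)$. Since the $N_i$ are disjoint,
$$\frac{d}{ds}\mathrm{Length}=-\int\kappa V\le-\frac12\int\kappa^2+C\int(1+|\kappa|)\le C\cdot\mathrm{Length}.\qquad∎$$

### 3.3. A Hamiltonian path

The flow changes the areas of the faces. We compensate by a controlled motion of $\Gamma$ itself.

**Lemma 3.2.** *For $0\le s\le S_0$ there are an isotopy $h_s$ with $h_0=\mathrm{id}$ and a Hamiltonian path $g_s$ with $g_0=g$ such that*
$$g_sh_s(L_i)=L_{i,s}.$$
*The $C^2$-norms of $h_s^{\pm1}$ and the speed of $h_s$ are at most $C$. For any lift of the path $g_s$ to $\mathcal G$, with generator $H_s$, there is a continuous function $\mu$ such that*
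$$|H_s(g_sz)-\Theta_{g_s}(z)-\mu(s)|\le C\qquad\text{for all }z\in h_s\Gamma. \tag{3.3}$$

*Proof.* By Lemma 3.1 there is a smooth isotopy $f_s$ with $f_0=g$ and $f_s(L_i)=L_{i,s}$. Let $\dot f_s$ be its velocity field, and put
$$\lambda^f_s=\int_0^sf_\tau^*(\iota_{\dot f_\tau}\omega)\,d\tau .$$
Then $d\lambda^f_s=f_s^*\omega-\omega$. The restriction of $\lambda_s^f$ to $\Gamma$ defines a class $y(s)\in H^1(\Gamma;\mathbb R)$, which records the area swept by each cycle.

Choose vector fields whose contractions with $\omega$ restrict to a basis of $H^1(\Gamma;\mathbb R)$. Consider the time-one maps of their linear combinations. By Stokes' theorem, the class swept along a path in this family depends only on its endpoints. By the inverse function theorem we can reparametrize the family as $h^y$, for $y$ in a closed ball $\mathcal B\subset H^1(\Gamma;\mathbb R)$, so that $h^0=\mathrm{id}$ and the class swept from $h^0$ to $h^y$ is $y$. As long as $y(s)\in\mathcal B$, put $h_s=h^{y(s)}$.

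The form $\lambda_s^f-\lambda_s^h$ has zero periods on $\Gamma$. Its primitive on $\Gamma$ extends smoothly to $\Sigma$, because $\Gamma$ has only transverse double points. Hence $f_s^*\omega-h_s^*\omega$ has a primitive that vanishes on every $TL_i$.

Moser's method now gives an isotopy $k_s$, with $k_0=\mathrm{id}$, that preserves each $L_i$ and satisfies $k_s^*f_s^*\omega=h_s^*\omega$. The path $g_s=f_sk_sh_s^{-1}$ is symplectic. Since $g_sh_s$ and $h_s$ sweep the same class, the flux of $g_s$ vanishes on the cycles of $\Gamma$. These generate $H_1(\Sigma)$, so the path is Hamiltonian.

Let $e$ be an edge of $h_s\Gamma$, from $z$ to $z'$. By (2.2) and $|W|\le1$,
$$\int_{g_se}V\,d\ell=\Theta_{g_s}(z')-\Theta_{g_s}(z)+O(1). \tag{3.4}$$
Summing over the cycles of a fixed basis gives $|y'(s)|\le C$. So $y(s)$ stays in $\mathcal B$ for $s\le S_0$, and $h_s$ has the stated bounds.

Finally, the velocity of $g_sh_s$ is $X_{H_s}+(g_s)_*\dot h_s$. Since $g_s$ is symplectic, the flux of the second term across $g_se$ is $O(1)$. Therefore
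$$\int_{g_se}V\,d\ell=H_s(g_sz')-H_s(g_sz)+O(1).$$
This and (3.4) also hold for subarcs of edges. As $\Gamma$ is connected, (3.3) follows. ∎

## 4. The PSS-image norm cannot decrease quickly

**Proposition 4.1.** *For all $g$, $\eta$ and $S\le S_0$,*
$$\gamma_{\rm im}(g)\le2\gamma_{\rm im}(g_S)+12\alpha+CS.$$

*Proof.* Estimate (3.3) controls $H_s$ only along the network. We push the carriers towards the network by composing with strong twists in the faces. Fix any lift of $g_S$ to $\mathcal G$, and lift the path $g_s$ accordingly.

**Step 1: the twists.** In each face of $\Gamma$ choose a smooth closed disc $\Delta$, by pushing the boundary inwards and rounding the corners. Put $\Delta_s=h_s\Delta$, and let $A=A(s)\le\alpha$ be its area. Take the discs so close to the faces that, for all $s\le S$:

1. $2\pi-KA+A'>0$;
2. estimate (3.3) holds, with a slightly larger $C$, on a neighbourhood of the complement of the open discs;
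3. the length and total absolute curvature of $\partial\Delta_s$ are at most $C$.

Property 1 can be arranged because it holds for the faces themselves, by (3.2).

Choose symplectic polar coordinates $(a,u)\in[0,A]\times\mathbb R/\mathbb Z$ on $\Delta_s$, smooth in $s$, with $\omega=da\wedge du$. Let $\xi$ be a smooth convex function that vanishes on $(-\infty,0]$ and has $\xi'>0$ on $(0,\infty)$.

For $\lambda\ge0$, let $b_s\in\mathcal G$ be generated by the function equal to $-\lambda\xi(A-a)$ on each disc and to $0$ elsewhere. It turns the level circle $a$ through $m=\lambda\xi'(A-a)$ full turns. By convexity,
$$0\le\lambda\xi(A-a)\le m(A-a). \tag{4.1}$$
Outside the discs we put $m=0$.

**Step 2: $|c(b_s^{\pm1})|\le2\alpha$.** Cap each fixed point of $b_s^{\pm1}$ inside its disc, or by a constant if it lies outside the discs. Its action then has modulus $\lambda\xi+ma\le m\alpha$, and some $v$ has $\theta(v)$ within $\pi$ of $\pm2\pi m$.

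On $S^2$, adding $n$ spheres to the capping changes $\theta$ by $4\pi n$ and the action by $-n\,\mathrm{Area}(\Sigma)$. On other surfaces $n=0$. A carrier therefore has $m\le2+2|n|$. So either $|c(b_s^{\pm1})|\le2\alpha$, or
$$|c(b_s^{\pm1})|\ge\mathrm{Area}(\Sigma)-4\alpha>2\alpha.$$
By continuity in $\lambda$, starting from $\lambda=0$, the first alternative always holds.

Put
$$c_1(s)=c(g_sb_s^{-1}),\qquad c_2(s)=c\big((g_sb_s)^{-1}\big).$$
By (C2), these differ from $c(g_s)$ and $c(g_s^{-1})$ by at most $2\alpha$. In particular they are bounded independently of $\lambda$.

**Step 3: two formulas.** Let $\sigma=\pm1$, and let $B_s^\sigma$ generate the path $s\mapsto b_s^\sigma$. Both $B^\sigma_s$ and $\Theta_{b_s^\sigma}$ vanish outside the open discs. For $z$ on the level circle $a$,
$$\Theta_{b_s^\sigma}(z)=\sigma\big(m(2\pi-Ka)-K\lambda\xi\big)+E_1,\qquad B_s^\sigma(b_s^\sigma z)=-\sigma mA'+E_2. \tag{4.2}$$
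Here $|E_1|\le\pi+2\oint|\kappa|\,d\ell$ and $|E_2|\le\oint|\partial_sa|\,du$, with both integrals taken over the level circle.

For the first formula, follow a vector tangent to the circle. Each full turn contributes $2\pi-Ka$, by Gauss–Bonnet.

For the second, $B_s^\sigma(b_s^\sigma z)$ is the integral along the orbit of the $s$-derivative of the Hamiltonian, which is $-\sigma m(A'-\partial_sa)$. The area enclosed by a level circle does not depend on $s$, so $\oint\partial_sa\,du=0$. Only the last incomplete turn contributes to $E_2$.

The errors $E_1$ and $E_2$ are bounded independently of $\lambda$ throughout the disc, including its centre by continuity. On a neighbourhood of $\partial\Delta_s$ that does not depend on $\lambda$, they are bounded by $C$. This follows from property 3 and the bound on the speed of $h_s$.

**Step 4: the generator at carriers.** Let $z$ be a capped fixed point of $g_sb_s^\sigma$ that comes from a carrier for $c_1$ (if $\sigma=-1$) or for $c_2$ (if $\sigma=1$). Then $|\theta|\le3\pi$, and the action is $\mathcal A=c_1$ or $\mathcal A=-c_2$ respectively. Put $z'=b_s^\sigma z$. By (2.1),
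$$\Theta_{g_s}(z')+\Theta_{b_s^\sigma}(z)=K\mathcal A+O(1). \tag{4.3}$$
Hence $\Theta_{b_s^\sigma}(z)$ is bounded independently of $\lambda$ and $s$.

If $z$ lies in a disc, then (4.1) gives
$$m(2\pi-Ka)-K\lambda\xi\ge m(2\pi-|K|A)\ge\pi m.$$
So $m$ is also bounded independently of $\lambda$ and $s$. Since $m=\lambda\xi'(A-a)$, both $A-a$ and $m(A-a)$ tend to $0$ uniformly as $\lambda\to\infty$.

Fix a large $\lambda$. Then (3.3) applies at $z'$, the errors in (4.2) are $O(1)$, and
$$\Theta_{b_s^\sigma}(z)=\sigma m(2\pi-KA)+O(1).$$
Combining these facts with (4.3), the generator of the path $g_sb_s^\sigma$ at $z$ is
$$H_s(g_sz')+B_s^\sigma(z')=\mu(s)+K\mathcal A-\sigma m\,(2\pi-KA+A')+O(1).$$
The same formula holds outside the discs, with $m=0$.

By property 1, the term containing $m$ has the sign of $-\sigma$. Inverting a path changes the sign of its generator at fixed points. So Lemma 2.1 gives, almost everywhere,
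$$c_1'\ge\mu+Kc_1-C,\qquad c_2'\ge-\mu+Kc_2-C.$$
Adding and integrating,
$$(c_1+c_2)(0)\le e^{-KS}(c_1+c_2)(S)+CS.$$
By Step 2 and $e^{-KS}\le 2$,
$$c(g)+c(g^{-1})\le2\big(c(g_S)+c(g_S^{-1})\big)+12\alpha+CS.$$
Take the infimum over the lifts of $g_S$. ∎

## 5. The flow straightens $\gamma$-small maps

### 5.1. Floer matrices

Put $\hbar=\alpha/4$. In this section a *curve* is an embedded contractible circle whose two complementary components both have area greater than $2\hbar$. Let $\Lambda_0$ be the ring of Novikov series over $\mathbb F_2$ in a variable $T$, with nonnegative real exponents.

Let $L$ and $M$ be transverse curves. A *lune* from $x$ to $y$ is an orientation-preserving immersed bigon with convex corners, whose boundary runs from $x$ to $y$ along $M$ and returns along $L$. Let $D(L,M)$ be the matrix indexed by $L\cap M$ whose $(y,x)$ entry is $\sum T^{\rm area}$, summed over these lunes. Lunes correspond to rigid holomorphic strips, and these strips are regular [dSRS]. Thus $D(L,M)$ is the Floer differential.

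Call a matrix $D$ *$(a,b)$-acyclic* if
$$DR+RD\equiv T^aI\pmod{T^b}$$
for some matrix $R$ over $\Lambda_0$. This property persists when $a$ increases or $b$ decreases. The empty matrix always has it. Comparing exponents shows:

**(∗)** If $D$ is nonempty and $(a,b)$-acyclic with $a<b$, then $D$ contains a term with exponent at most $a$. In particular $a\ge0$.

**Lemma 5.1.** *Let $k\in\mathrm{Ham}(\Sigma,\omega)$ have $\gamma(k)<e$, and let $L$ and $kL$ be transverse to $M$. Suppose $a\ge0$ and $b\le2\hbar$. If $D(L,M)$ is $(a,b)$-acyclic, then $D(kL,M)$ is $(a+e,b)$-acyclic.*

*Proof.* We use the multiplication operators of Kislev and Shelukhin [KS], below the bubbling threshold. Write $D$ and $D'$ for the two matrices. Choose $H$ generating $k$, and cycles $x\in CF(H)$ and $y\in CF(\bar H)$ representing the fundamental class, with $\mathcal A(x)+\mathcal A(y)<e$.

Let $F$ count strips with an interior puncture at which $x$ is inserted, for a flat Hamiltonian connection. A strip asymptotic to the capped orbit $x_i$ of $x$ has weight $T^{\text{energy}+\mathcal A(x)-\mathcal A(x_i)}$. Define $G$ in the same way using $y$.

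Letting the two punctures collide gives a homotopy from $FG$ to multiplication by the pair-of-pants product of $x$ and $y$. Compute this product in the complex of a $C^2$-small Morse function with one maximum. It equals that maximum, the only generator in its degree, and the maximum acts as the identity up to homotopy.

Modulo $T^{2\hbar}$ only curves of energy less than $2\hbar$ contribute, so no discs or spheres bubble off. The perturbations needed for transversality have arbitrarily small curvature, which we absorb by multiplying by small powers of $T$. We obtain matrices $F,G,R'$ over $\Lambda_0$ with
$$D'F\equiv FD,\qquad GD'\equiv DG,\qquad FG\equiv T^eI+D'R'+R'D'\pmod{T^{2\hbar}}.$$
If $R$ witnesses the hypothesis, then $FRG+T^aR'$ witnesses the conclusion. ∎

### 5.2. Floer matrices under the flow

Let $L_s$ and $M_s$, for $0\le s\le S\le S_0$, be curves that solve (3.1) and are transverse at times $0$ and $S$. They are transverse except at finitely many times.

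At a transverse intersection point, let $\vartheta\in(0,\pi)$ be the angle from $TM_s$ to $TL_s$. Put
$$\hat\vartheta=\vartheta+W(TL_s)-W(TM_s)\in(0,\pi).$$
Let $\operatorname{osc}(s)$ be the oscillation of $\hat\vartheta$ over $L_s\cap M_s$, taken to be $0$ if this set is empty.

**Lemma 5.2.**

*(i) Suppose $D(L_0,M_0)$ is $(a,\hbar)$-acyclic, $a+2\pi S<\hbar$, and $L_S\cap M_S\neq\emptyset$. Then*
$$a\ge\int_0^Se^{-Ks}\big(\pi-\operatorname{osc}(s)\big)\,ds.$$

*(ii) If $L_S\cap M_S=\emptyset$, then $D(L_0,M_0)$ is $(5\pi S,\hbar/2)$-acyclic.*

*Proof.* Let $D_s$ be $D(L_s,M_s)$ with all exponents multiplied by $e^{-Ks}$.

*Intervals without tangencies.* On such an interval $[s_0,s_1]$ the lunes persist. By (3.2), the area $A$ of a lune from $x$ to $y$ satisfies
$$(e^{-Ks}A)'=e^{-Ks}\big(-\pi+\hat\vartheta(y)-\hat\vartheta(x)\big).$$
With all integrals over $[s_0,s_1]$, put
$$\tau=\pi\int e^{-Ks}ds,\qquad \nu=\int e^{-Ks}\operatorname{osc}(s)\,ds\le\tau,\qquad \Pi=\operatorname{diag}\big(T^{\int e^{-Ks}\hat\vartheta\,ds}\big).$$
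Then
$$D_{s_1}=T^{-\tau}\,\Pi D_{s_0}\Pi^{-1}. \tag{5.1}$$
The exponents in $\Pi$ differ from one another by at most $\nu$. Replacing $R$ by $T^\nu\Pi^{\pm1}R\,\Pi^{\mp1}$ therefore gives two rules:

- if $D_{s_0}$ is $(a,b)$-acyclic, then $D_{s_1}$ is $(a-\tau+\nu,\,b-\tau)$-acyclic;
- if $D_{s_1}$ is $(a,b)$-acyclic, then $D_{s_0}$ is $(a+\tau+\nu,\,b)$-acyclic.

At a tangency time $s_*$, formula (5.1) defines one-sided limits $D_-$ and $D_+$. The rules extend to these limits.

*Crossing a tangency.* We claim that if $a\ge0$ and $b\le\hbar$, then $(a,b)$-acyclicity passes between $D_-$ and $D_+$ with an arbitrarily small change of $a$ and $b$.

For $s$ near $s_*$, modify $L_s$ and $M_s$ by small bumps, each away from the other curve, so that their enclosed areas equal those at time $s_*$. Choose the bumps smoothly in $s$ and zero at $s_*$. The modified pair has the same intersection points and the same lunes, and both modified curves move by Hamiltonian isotopies.

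Under Hamiltonian isotopies, the derivative of the area of a lune is the difference of the values of a bounded function at its two corners. The modified and unmodified areas have the same limit at $s_*$. So the modified matrix at time $s$, rescaled by $e^{-Ks_*}$, is conjugate to $D_\pm$ by a diagonal matrix with exponents $O(|s-s_*|)$.

The modified pairs just before and just after $s_*$ differ by Hamiltonian maps of arbitrarily small Hofer norm. After applying one symplectomorphism to both curves of a pair, only the first curve moves. Lemma 5.1 now proves the claim.

*Conclusion.* For (i), propagate forwards. The intersection is nonempty at all times. The first parameter stays below the second, because $a+2\pi S<\hbar$. By (∗) the first parameter stays nonnegative, so the claim applies at each tangency. At time $S$, this parameter equals $a-\int_0^S e^{-Ks}(\pi-\operatorname{osc})\,ds$, up to an arbitrarily small error. This proves (i).

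For (ii), propagate backwards from the empty matrix, which is $(0,\hbar)$-acyclic. The first parameter increases by at most $4\pi S$ plus an arbitrarily small error. ∎

### 5.3. Straightening

**Proposition 5.3.** *Let $0<S\le S_0$ and $\gamma(g)<jS/2$. If $\eta$ is small enough, depending on $g$, then $g_S$ moves every point by at most $9r$.*

*Proof.* Choose $e$ with $\gamma(g)<e<jS/2$. We first show that $L_{i,S}\subset B(o_i,5r)$ for each $i$.

**An outer barrier.** For $|\rho-4r|\le w/2$, let $M_s^\rho$ be the solution starting at $\partial B(o_i,\rho)$. For $s\le S_0$ it is a round circle of radius within $w$ of $4r$. The derivative of its radius with respect to $\rho$ is at least $1/2$.

Call $(\rho,s)$ *bad* if $L_{i,s}$ meets $M_s^\rho$ somewhere at an angle at most $\eta$. At such a point, the derivative of $d(\cdot,o_i)$ along $L_{i,s}$ has modulus at most $\eta$. So for fixed $s$, the set of bad $\rho$ has measure at most
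$$2\eta\,\mathrm{Length}(L_{i,s})\le2\eta\,e^{CS}\,\mathrm{Length}(gL_i).$$
The constant $C$ does not depend on $\eta$, so this bound tends to $0$ with $\eta$.

By the theorems of Fubini and Sard, for small $\eta$ we can choose $\rho$ such that the bad times have measure at most $S/2$, and $M_s=M_s^\rho$ is transverse to $L_{i,s}$ at times $0$ and $S$. One $\eta$ works for all $i$.

At a time that is not bad, every intersection point has $\vartheta\in[\eta,\pi-\eta]$. The angle plus $W$ is increasing, and $p(\pm\eta)=\pm j$. Hence $\hat\vartheta\in[j,\pi-j]$ and $\operatorname{osc}(s)\le\pi-2j$. It follows that
$$\int_0^Se^{-Ks}\big(\pi-\operatorname{osc}(s)\big)\,ds\ge\frac12\cdot2j\cdot\frac S2>e.$$
Since $L_i\cap M_0=\emptyset$, Lemma 5.1 shows that $D(gL_i,M_0)$ is $(e,\hbar)$-acyclic. For small $S_0$ we have $e+2\pi S<\hbar$. Lemma 5.2(i) therefore gives
$$L_{i,S}\cap M_S=\emptyset.$$

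**The curve lies inside the barrier.** Choose a circle $L_k$ that crosses $L_i$. Let $M'_0$ be a circle about $o_k$, of radius very close to $r$ and transverse to $gL_i$. It evolves through round circles $M'_s\subset B(o_i,3r)$.

The matrix $D(L_i,M'_0)$ is nonempty. Its exponents are at least some $a_0>0$ that depends only on $\Gamma$.

Suppose $L_{i,S}\cap M'_S=\emptyset$. Then Lemma 5.2(ii), followed by Lemma 5.1 for $g^{-1}$, shows that $D(L_i,M'_0)$ is $(5\pi S+e,\hbar/2)$-acyclic. This contradicts (∗) once $6\pi S_0<\min(a_0,\hbar/2)$.

So $L_{i,S}$ meets $B(o_i,3r)$ and misses $M_S$. Hence $L_{i,S}\subset B(o_i,5r)$.

**The faces.** Let $F\subset B(o_i,r)$ be a face of $\Gamma$. Its boundary lies on circles $L_k$ with $d(o_k,o_i)\le2r$. So the boundary of $g_Sh_SF$ lies in $B(o_i,7r)$. The complement of this ball is connected and has area greater than $\alpha$. Therefore $g_Sh_SF\subset B(o_i,7r)$.

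For small $S_0$ we also have $h_SF\subset B(o_i,2r)$. The closures of the sets $h_SF$ cover $\Sigma$, and the proposition follows. ∎

**Proof of Theorem 3.** By (C4), choose $r$ so small that $12\alpha<\varepsilon/3$ and every Hamiltonian diffeomorphism moving points by at most $9r$ has $\gamma_{\rm im}<\varepsilon/6$. Make the choices of §3.2, and choose $S\le S_0$ with $CS<\varepsilon/3$. Propositions 4.1 and 5.3 show that $\delta=jS/2$ works. ∎

## 6. Braids and entropy

For Hamiltonian diffeomorphisms and freely homotopic fixed points, $\gamma$-stability of braids already follows from Theorem 3 and [AMS]. We now prove the general case.

The use of positivity of intersections comes from [AM], and the gluing of PSS planes to pairs of pants comes from [AMS]. Hutchings [H] excludes multiply covered orbits by ECH partition conditions. We use a root of unity instead.

### Proof of Theorem 1

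Let $N$ be the largest period in $P$, and let $P_k$ be the set of points of $P$ of minimal period $k$.

**Step 1: an energy threshold.** Fix a fibrewise complex structure on $Y_\varphi$. There is $e_0\in(0,\mathrm{Area}(\Sigma))$ with the following property. For all $C^\infty$-close maps and complex structures, every nonconstant Floer cylinder of the $k$-th iterate with an end at the continuation of $P_k$ has energy greater than $2e_0$. Here we allow the complex structure to be perturbed on the $k$-fold cover.

This is the usual compactness argument, as in [AM, H]. Such a cylinder must leave an isolating tube around the orbit. Translate it so that it first touches the boundary of the tube at parameter $0$, coming from that end. If the energies tended to $0$, these loops would converge to a $k$-periodic orbit of $\varphi$ that lies in the closed tube and touches its boundary. This is impossible.

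This determines $\mathcal U$. By Theorem 3, choose $\delta$ so that $\gamma(g)<\delta$ implies $\gamma_{\rm im}(g)<e_0/N$.

Keeping $\psi=\varphi'g$ fixed, perturb $\varphi'$ and $g$ slightly so that both are nondegenerate. Rename $\varphi'$ as $\varphi$, and the continuation of $P$ as $P$. Choose $H$ generating $g$, and cycles $x\in CF(H)$ and $y\in CF(\bar H)$ that represent the fundamental class, lie in the images of PSS maps, and satisfy
$$\mathcal A(x)+\mathcal A(y)<e_0/N. \tag{6.1}$$

**Step 2: continuation matrices.** Put $Y=Y_\varphi$, with its closed $2$-form $\omega_\varphi$, and identify $Y_\psi$ with $Y$ using $H$.

Consider the bundle $\mathbb R\times Y\to\mathbb R\times S^1$ with one point of the base removed. It carries the flat pair-of-pants connection, with holonomy $\varphi$ at the input end, $H$ at the puncture, and $\psi$ at the output end. There is a similar connection from $\psi$ to $\varphi$, with $\bar H$ at the puncture. Choose generic fibrewise complex structures and arbitrarily small generic perturbations of these connections.

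For each period $k$, pull these data back to the $k$-fold cover of the cylinder. Insert $x$, respectively $y$, at all $k$ punctures. Together with the cappings of the inserted orbits, a holomorphic section $u$ defines a cylinder in $Y$. Let $[u]$ be its class in the abelian group of integral $2$-currents in $Y$ modulo boundaries. We work in the group ring, with monomials $z^{[u]}$, and call $\int_u\omega_\phi$, with $\phi=\varphi$, the *area* of the monomial.

For $p\in P_k$ and $q\in\mathrm{Fix}(\psi^k)$, let
$$U(q,p)=\sum z^{[u]},\qquad V(p,q)=\sum z^{[v]}.$$
The sums run over rigid sections of energy less than $e_0$, from $p$ to $q$ and from $q$ to $p$ respectively. We may assume that no rigid section has energy exactly $e_0$.

These sections are regular. Indeed, they have an end at a simple orbit, so no nontrivial deck transformation preserves them, and perturbations of the data downstairs suffice for transversality. The same applies to sections of any index with such an end.

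The moduli spaces are also compact. The energy bound excludes sphere bubbles, and by Step 1 it excludes breaking at the end on $P_k$. A nonconstant cylinder breaking off at a puncture has positive index.

The same is true at the $\psi^k$ end. A nonconstant cylinder there covers a simple one, which has positive index by genericity. In dimension two, up to an overall sign convention, the Conley–Zehnder index is $\lfloor\rho\rfloor+\lceil\rho\rceil$, where $\rho$ is the rotation number. A strict inequality between two such indices persists when both rotation numbers are multiplied by a positive integer. So the cover has positive index too.

There are thus no broken configurations of index $0$. The sums are finite, and they are unchanged by a small generic perturbation of the data on the cover.

We claim that, for $p,p'\in P_k$,
$$\sum_qV(p',q)\,U(q,p)=\delta_{pp'}+\text{terms of positive area}. \tag{6.2}$$
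By the preceding paragraph we may check this for generic data on the cover. Let the punctures collide in pairs, as in Lemma 5.1. For the operators without the energy cutoff this gives
$$VU=\mathrm{id}+\partial R+R\partial,$$
where $\partial$ is the Floer differential of $\varphi^k$.

All connections involved are flat up to an arbitrarily small error. So the area of a configuration equals its energy minus the actions of the inserted orbits, up to that error. By (6.1), its area exceeds its energy minus $e_0$.

In particular, every term of $R$ has area greater than $-e_0$. By Step 1, all terms of $\partial R+R\partial$ between points of $P_k$ have positive area. The terms of $VU$ removed by the energy cutoff also have positive area. This proves (6.2).

**Step 3: selecting distinct simple orbits.** Let $\zeta\in\overline{\mathbb F}_2$ be a root of the $k$-th cyclotomic polynomial. Then $\zeta^k=1$, and
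$$1+\zeta^d+\zeta^{2d}+\dots+\zeta^{k-d}=0\qquad\text{for every proper divisor }d\text{ of }k. \tag{6.3}$$

Choose representatives $p_1,\dots,p_n$ of the orbits in $P_k$. Choose one representative $q$ of each $\psi$-orbit in $\mathrm{Fix}(\psi^k)$, and let $d(q)$ be its minimal period. Define
$$\hat V_{iq}=\sum_{l=0}^{k-1}\zeta^l\,V(\varphi^lp_i,q),\qquad \hat U_{qi}=\sum_{l=0}^{d(q)-1}\zeta^l\,U(\psi^lq,p_i).$$
Deck transformations give $V(\varphi p,\psi q)=V(p,q)$. Hence, by (6.2),
$$(\hat V\hat U)_{i'i}=\sum_{l=0}^{k-1}\zeta^l\,(VU)(\varphi^lp_{i'},p_i)=\delta_{i'i}+\text{terms of positive area}.$$
The same symmetry and (6.3) give $\hat V_{iq}=0$ whenever $d(q)<k$.

The monomial $z^0$ has coefficient $1$ in $\det(\hat V\hat U)$. Expand this determinant by the Cauchy–Binet formula. We obtain:

- $n$ distinct simple orbits of $\psi$ of period $k$;
- sections $u_1,\dots,u_n$ joining the orbits of $P_k$ bijectively to these orbits;
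- sections $v_1,\dots,v_n$ joining these orbits bijectively back to those of $P_k$.

Moreover,
$$\sum_i\big([u_i]+[v_i]\big)=0. \tag{6.4}$$
Do this for every period $k$, and let $Q$ be the resulting set of orbits of $\psi$.

**Step 4: the braid isotopy.** Every capped orbit in $x$ is the asymptote of a regular rigid plane, for one and the same PSS datum. Glue this datum into the puncture with a long neck. By the gluing theorem, the finitely many $u_i$ become cylinders in $\mathbb R\times Y$ that are holomorphic for a single almost complex structure. They are unbranched covers of the base, and their classes are unchanged. Do the same for the $v_i$, using $y$.

The asymptotic orbits are distinct and simple, so there are no double points near the ends. By positivity of intersections, all double points are isolated and count positively.

Compactify the cylinders, concatenate the $u_i$ with the $v_i$, and identify the two ends. After smoothing the seams, this gives a closed immersed surface $Z\subset S^1\times Y$ transverse to the fibres $\Sigma$. Its normal bundle is the vertical tangent bundle $E$.

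By (6.4), $Z$ is homologous to $S^1\times P$. The latter is embedded and has trivial normal bundle. So $Z\cdot Z=0$ and $\langle c_1(E),Z\rangle=0$. The double point formula gives
$$2\,\#\{\text{double points of }Z\}=Z\cdot Z-\langle c_1(E),Z\rangle=0.$$
Thus the cylinders $u_i$ are embedded and pairwise disjoint. Their slices form an isotopy of braids from $P$ to $Q$. ∎

### Proof of Theorem 2

We may assume $h_{\rm top}(\varphi)>0$. By [AM, Theorem B.1], $\varphi$ has a hyperbolic periodic orbit $P$ such that the exponential growth rate of $\varphi$ on $\pi_1(\Sigma\setminus P)$ exceeds $h_{\rm top}(\varphi)-\varepsilon$. This growth rate depends only on the conjugacy class of the mapping class relative to the orbit. It is a lower bound for the entropy of any diffeomorphism in that class [B].

Take $\delta$ and $\mathcal U$ from Theorem 1. Isotopic braids give conjugate relative mapping classes. So the desired inequality holds whenever $\varphi'g$ is nondegenerate.

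In general, choose $g_n\to g$ in $C^\infty$ with $\varphi'g_n$ nondegenerate and $\gamma(g_n)<\delta$. Entropy is upper semicontinuous in the $C^\infty$ topology [Y, N]. Therefore
$$h_{\rm top}(\varphi'g)\ge\limsup_n h_{\rm top}(\varphi'g_n)\ge h_{\rm top}(\varphi)-\varepsilon.\qquad∎$$
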